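\documentclass[12pt]{amsart}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem*{Str}{Strategy}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\title[Fiber space structures below the middle dimension]{Finiteness of fiber space structures of klt Calabi--Yau pairs below the middle dimension}
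\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An irreducible Calabi--Yau variety $X$ of any dimension $n$ has, up to birational automorphisms, only finitely many fiber space structures $X\to B$ with $\dim B<n/2$ or $\dim B\ge n-2$. We prove this, together with a version for all klt Calabi--Yau pairs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The cone conjecture of Morrison, Kawamata and Totaro \cite{Mor93,Kaw97,Tot10} describes the nef and movable cones of a klt Calabi--Yau pair modulo its symmetries. One part of it concerns fiber space structures, or fibrations, that is, contractions $X\to B$ with $\dim B<\dim X$.

\begin{Conj}\label{conj}
A projective klt Calabi--Yau pair $(X,\Delta)$ has finitely many fibrations up to $\Aut(X,\Delta)$.
\end{Conj}

We also consider the birational form of this statement. Let $\Bir(X,\Delta)$ be the group of crepant birational self-maps. A set of fibrations is \emph{finite up to $\Bir(X,\Delta)$} if the subfields $\C(B)\subset\C(X)$ lie in finitely many orbits.

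For surfaces the cone conjecture is a theorem \cite{Tot10}. In dimension $3$, after partial results in \cite{OP98,Sze99,OS01}, Conjecture \ref{conj} was proved by Xu \cite{Xu25}.

In higher dimensions, the cone conjecture is known for finite quotients of products of abelian and symplectic varieties \cite{Gac25}. Xu \cite{Xu26} proved it for rationally connected pairs, assuming the existence of good minimal models. Much less is known for the remaining building blocks, the irreducible Calabi--Yau varieties. Their polarizations of bounded volume form finitely many orbits \cite{Ser26}, and their abelian and K3 fibrations are birationally bounded \cite{EFGMS}. From dimension $4$ on, however, the fibers can be Calabi--Yau varieties of dimension at least $3$, and these are not known to be bounded.

Our main result allows such fibers. The factors in the statement are those of the Beauville--Bogomolov decomposition of a $\Q$-factorial terminalization, see Theorem \ref{decomp}.

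\begin{Thm}\label{main}
Let $(X,\Delta)$ be a projective klt Calabi--Yau pair of dimension $n$, with $\Delta$ a $\Q$-divisor. Let $m$ be the least dimension of an irreducible Calabi--Yau factor of dimension at least $6$, with $m=\infty$ if there is none.

(1) The fibrations $X\to B$ with $\dim B<m/2$ or $\dim B\ge n-2$ are finite up to $\Bir(X,\Delta)$.

(2) Among the fibrations with $\dim B\ge n-2$, those with $\dim B\le2$ are finite up to $\Aut(X,\Delta)$. So are those with rationally connected base, if good minimal models exist in dimension at most $n-1$.
\end{Thm}

\begin{Rem}
For $n=3$, part (2) is the finiteness theorem of \cite{Xu25}. For $n\le5$, part (1) covers all fibrations. The hypothesis on good minimal models is \cite[Assumption 1.1]{Xu26}. It holds in dimension at most $3$, and a general proof has been announced in \cite{Ope26}. Part (1) does not use it.
\end{Rem}

The central case, which includes all strict Calabi--Yau manifolds, reads as follows. We write $F$ for a general fiber and $q(F)=h^1(F,\cO_F)$.

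\begin{Cor}\label{cor}
Let $X$ be an irreducible Calabi--Yau variety of dimension $n$.

(a) The fibrations with $\dim B<n/2$, or $\dim B\ge n-2$, or $q(F)>0$, are finite up to $\Bir(X)$.

(b) Let $b<n/2$, and assume that good minimal models exist in dimension at most $2b$. Then the fibrations with $\dim B=b$ and $q(F)=0$ are finite up to $\Aut(X)$.
\end{Cor}

The main new input is a finiteness statement in which no group appears.

\begin{Thm}\label{factor}
Let $(X,\Delta)$ be a projective klt Calabi--Yau pair and let $b\ge1$. There are finitely many contractions $X\to Y_1,\dots,X\to Y_r$ with $\dim Y_i\le 2b$ such that every fibration $X\to B$ with $\dim B=b$ and $q(F)=0$ factors through one of them.
\end{Thm}

\begin{Rem}
The bound $2b$ is optimal. To see this, take a rational elliptic surface $S$ with infinitely many conic bundles, and consider their products $S^b\to(\mathbb P^1)^b$.
\end{Rem}

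\begin{Rem}
We do not prove Conjecture \ref{conj} in full, even in its birational form. What is missing there is the case of an irreducible Calabi--Yau factor with $q(F)=0$ and $n/2\le\dim B\le n-3$. This first occurs for sixfolds fibered over threefolds. By Proposition \ref{degree}, it would suffice to bound the degrees of the fibers. We prove nothing about birational contractions of irreducible Calabi--Yau varieties.
\end{Rem}

\begin{Str}
To prove Theorem \ref{factor}, we take a component $V$ of the Zariski closure in $N^1(X)$ of the classes defining the fibrations. If $q(F)=0$, then tangent vectors to $V$ are vertical divisors, so short tangent segments are effective. By the cone theorem, a fixed effective divisor is asymptotically nef on the fibers of a generic sequence in $V$. Below the middle dimension these two facts force equality in the Hodge index theorem, and the fibrations must have a common refinement.

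The rest follows the outline of \cite{Xu25}: boundedness implies finiteness, and automorphisms of a base are lifted to the total space. We obtain the necessary boundedness from a slope inequality for jets (Section \ref{s4}). We also prove a version of the lifting theorem \cite[Theorem 5.4]{Xu25} for arbitrary fibers (Section \ref{s5}).
\end{Str}

\section{Preliminaries}

Varieties are normal and projective over $\C$, and boundaries have rational coefficients. A \emph{Calabi--Yau pair} is a klt pair with $K_X+\Delta\equiv0$, hence $K_X+\Delta\sim_\Q0$. The target of any contraction of $X$ again underlies a Calabi--Yau pair \cite[Theorems 0.1, 0.2]{Amb05}. The group $\Aut^0(X,\Delta)$ is an abelian variety of dimension $q(X)$, by \cite[Proposition 4.6]{Amb05} and \cite[Theorem 4.5]{XuJ20}. We use \cite{BCHM} freely for $\Q$-factorializations, extractions and ample models of big divisors.

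\subsection{Rational fibrations}

Let $(X,\Delta)$ be a $\Q$-factorial Calabi--Yau pair. We identify the spaces $N^1$ of its small $\Q$-factorial modifications (SQMs). The Weil divisors form a lattice in $N^1(X)$.

A \emph{rational fibration} is a fibration $f\colon X^+\to B$ of an SQM. We put $K_f=\C(B)$, and we let $\alpha_f$ denote the pullback of some ample divisor on $B$. A set of rational fibrations is \emph{birationally finite} if the fields $K_f$ lie in finitely many orbits of the pseudo-automorphism group $\PsAut(X,\Delta)$. For a terminal pair this group equals $\Bir(X,\Delta)$.

\begin{Lem}\label{faces}
Suppose that every $\alpha_f$ has a $\PsAut(X,\Delta)$-translate in a fixed polyhedral cone $\Pi$ of pseudo-effective classes. Then the set of all rational fibrations is birationally finite.
\end{Lem}

\begin{proof}
Let $\alpha_f,\alpha_{f'}$ lie in the relative interior of the same face of $\Pi$. Then $c\alpha_f-\alpha_{f'}$ is pseudo-effective for $c\gg0$. So $\alpha_{f'}\cdot C=0$ for a general complete intersection curve $C$ in a general fiber of $f$. The polar divisor of any $u\in K_{f'}$ is bounded by a multiple of $\alpha_{f'}$, so $u$ is constant on $C$. Thus $K_{f'}\subset K_f$, and equality follows by symmetry.
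\end{proof}

\begin{Thm}[{\cite[Proposition-Definition 4.1, Theorem 3.8]{Loo14}}]\label{loo}
Let $\Gamma$ be a group of automorphisms of a lattice $\Lambda$ preserving an open nondegenerate convex cone $C\subset\Lambda_{\mathbb R}$. Let $C_+$ be the convex hull of the rational points of $\overline C$.

(1) If $\Gamma$ has finitely many orbits on the extreme points of the convex hull of $C\cap\Lambda$, then $C_+=\Gamma\cdot\Pi$ for a polyhedral cone $\Pi$.

(2) For polyhedral cones $\Pi_1,\Pi_2\subset C_+$, the set $\{\gamma\Pi_1\cap\Pi_2:\gamma\in\Gamma\}$ is finite.
\end{Thm}

\subsection{Polarizations of bounded volume}

\begin{Thm}\label{pol}
Consider Calabi--Yau pairs $(X',\Delta')$ of fixed dimension, with coefficients in a fixed finite set, together with an ample $\Q$-Cartier Weil divisor $D'$ of bounded volume.

(1) A fixed multiple of $D'$ is very ample, and $\Delta'$ has bounded degree.

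(2) If the pairs are all crepant birational to each other, then the triples $(X',\Delta',[D'])$ lie in finitely many isomorphism classes. Here $[D']$ is the numerical class.
\end{Thm}

Part (1) is Birkar's boundedness theorem \cite[Corollaries 1.4, 1.6]{Bir23}. Given (1), part (2) is \cite[Theorems A, B]{Ser26}, in the versions for klt pairs proved there.

\subsection{The decomposition theorem}

An \emph{irreducible Calabi--Yau variety} is a canonical variety of dimension $n\ge3$ with $K\sim0$, whose quasi-\'etale covers carry no nonzero reflexive $p$-forms for $0<p<n$.

\begin{Thm}\label{decomp}
Every Calabi--Yau pair has a quasi-\'etale Galois cover
\[
(X_0,\Delta_0)\times X_1\times X_2\times\dots\times X_s
\]
whose Galois group permutes the factors. Here all quasi-\'etale covers of $X_0$ are rationally connected, $X_1$ is an abelian variety, and each other factor is irreducible Calabi--Yau or irreducible symplectic.
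\end{Thm}

\begin{proof}
A product cover exists by \cite{MW21,HP19}. The condition on $X_0$ holds if $\dim X_0$ is chosen minimal. We explain how to make the cover Galois.

On the Galois closure $X''$ the tangent sheaf splits as $T=\bigoplus T_j$. Deck transformations preserve $T_0$, which is tangent to the maximal rationally connected fibration. They preserve $T_1$, which is tangent to the orbits of $\Aut^0(X'',\Delta'')$. For $j\ge2$, the quasi-\'etale covers of $X_j$ have stable tangent sheaf \cite{GGK19}, and so they have no vector fields or $1$-forms. Hence $\End(T)=\End(T_0\oplus T_1)\times\C^{s-1}$, and the deck transformations permute the $T_j$ with $j\ge2$. Therefore the fundamental groups of general leaves of the $T_j$ generate a normal subgroup of $\pi_1(X_{\rm reg})$. It is a product of finite index subgroups of the groups $\pi_1((X_j)_{\rm reg})$, and it defines the required cover.
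\end{proof}

A \emph{quotient} of a Calabi--Yau pair will mean a small $\Q$-factorialization of its quotient by a finite group, with the boundary given by the ramification formula.

\subsection{Primitive pairs}

\begin{Def}
A $\Q$-factorial Calabi--Yau pair $(X,\Delta)$ is \emph{primitive} if $q(X)=0$ and no subsheaf $\cN\subset\Omega_X^{[1]}$ with $0<\operatorname{rk}\cN<\dim X$ has $c_1(\cN)\equiv0$.
\end{Def}

\begin{Lem}\label{prim}
(1) A quotient of an irreducible Calabi--Yau variety is primitive.

(2) A quotient of a positive-dimensional factor $(X_0,\Delta_0)$ as in Theorem \ref{decomp} is primitive and has $K\not\equiv0$.

(3) A primitive pair with $K_X\not\equiv0$ is rationally connected.

(4) On any $\Q$-factorial Calabi--Yau pair, $-c_1(\cN)$ is pseudo-effective for every subsheaf $\cN\subset\Omega_X^{[1]}$.
\end{Lem}

\begin{proof}
In (1) and (2) we have $q=0$, so a subsheaf of rank $p>0$ with $c_1\equiv0$ has torsion determinant. Pull it back to the original variety and take the index $1$ cover of the determinant. This quasi-\'etale cover carries a nonzero $p$-form. In case (1) this forces $p=\dim X$, and in case (2) it is impossible.

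For (3), apply Theorem \ref{decomp}. The pullback of the cotangent sheaf of $X_1\times\dots\times X_s$ descends to a subsheaf of $\Omega^{[1]}_X$ with $c_1\equiv0$, so it is zero.

For (4), take a log resolution, and let $\tilde\Delta$ be the positive part of the crepant boundary. Then $K+\tilde\Delta$ is numerically equivalent to an effective exceptional divisor, so it has degree zero on the pullback of any movable curve class of $X$. Quotients of the orbifold cotangent sheaf have nonnegative degree by \cite[Theorem 1.3]{CP19}. So its subsheaves have nonpositive degree, and it contains the ordinary cotangent sheaf.
\end{proof}

\section{Fibrations below the middle dimension}

This section contains the proof of Theorem \ref{factor}.

\begin{Lem}\label{length}
Let $(Y,\Delta)$ be a Calabi--Yau pair, $H$ an ample divisor and $E$ an effective $\Q$-Cartier divisor. There is $c>0$ with the following property. If all curves contracted by a contraction $f$ of $Y$ have $H$-degree at least $\mu$, then $E+(c/\mu)H$ is $f$-nef.
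\end{Lem}

\begin{proof}
Choose $\varepsilon>0$ such that $(Y,\Delta+\varepsilon E)$ is klt. By the cone theorem and \cite{Kaw91}, the relative cone of curves is generated by its $E$-nonnegative part and by contracted curves $C$ with $-\varepsilon E\cdot C\le2\dim Y$. Take $c=2\dim Y/\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{factor}]
Choose a class $\alpha_f$ for each fibration in question, and let $S\subset N^1(X)_\Q$ be the set of these classes. The Zariski closure of $S$ has finitely many irreducible components. Treating them one at a time, we may assume that $S$ is dense in a geometrically irreducible variety $V$ defined over $\Q$.

Choose elements of $S$ forming a basis of the span of $V$, and let $H$ be their sum. It is semiample and defines a contraction $X\to Y$. Every class in $V$ vanishes on the contracted curves, so all our fibrations factor through $Y$. It remains to show that $\dim Y\le2b$.

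The general fibers of the induced maps $Y\to B$ still have $q=0$. So we may replace $X$ by $Y$. Now the span of $V$ contains the ample class $H$. Suppose for a contradiction that the fiber dimension $k=\dim X-b$ satisfies
\[
k\ge b+1 .
\]
Note that $\alpha^{b+1}\equiv0$ for all $\alpha\in V$, meaning that its products with divisor classes vanish, since this holds on $S$.

\step{Step 1: tangent segments are effective.}
Let $\alpha=\alpha_f\in S$ be a smooth point of $V$, and let $E\in T_\alpha V$ be rational. Differentiating $\alpha^{b+1}\equiv0$ gives $\alpha^bE\equiv0$. In particular $E\cdot H^{k-1}\cdot F=E^2\cdot H^{k-2}\cdot F=0$, so $E|_F\equiv0$ by the Hodge index theorem. As $q(F)=0$, the class $E$ is torsion on the generic fiber. So it is represented by a vertical $\Q$-Cartier divisor. Hence
\begin{equation}\label{eff}
\alpha+\varepsilon E\ \text{ is effective for small rational }\varepsilon>0 .
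\end{equation}

\step{Step 2: a limit of fibers.}
There are countably many proper closed subsets of $V$ defined over $\Q$. Choose fibrations $f_j$ such that each of these subsets contains only finitely many $\alpha_{f_j}$. There are finitely many numerical classes of curves of bounded $H$-degree, and none of them vanishes identically on $V$. So the least degree of a curve contracted by $f_j$ tends to infinity.

Let $F_j$ be a general fiber of $f_j$. The symmetric multilinear forms
\[
(D_1,\dots,D_k)\longmapsto\frac{D_1\cdots D_k\cdot F_j}{H^k\cdot F_j}
\]
on $N^1(X)$ are bounded, as one sees by evaluating on ample classes. After passing to a subsequence, they converge to a form $\Phi$ with $\Phi(H^k)=1$. Let $D$ be a fixed effective $\Q$-Cartier divisor. By Lemma \ref{length}, $D+\delta_jH$ is nef on $F_j$ for some $\delta_j\to0$. Therefore
\begin{equation}\label{pos}
\Phi(D_1\cdots D_k)\ge0\quad\text{for all effective }D_1,\dots,D_k .
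\end{equation}

\step{Step 3: equality in the Hodge index theorem.}
Let $c\le k$ be maximal such that $\Phi(\alpha^cH^{k-c})$ does not vanish identically on $V$. We have $c\ge1$, because $H$ lies in the span of $V$. We also have $c\le b\le k-1$. Let $\alpha\in S$ be a smooth point of $V$ with $\Phi(\alpha^cH^{k-c})\ne0$. Such points are Zariski dense. Put
\[
Q(D,D')=\Phi(D\,D'\,\alpha^{c-1}H^{k-c-1}).
\]
By the Hodge index theorem on the $F_j$, the form $Q$ has at most one positive eigenvalue. The polynomial $\Phi(\alpha^{c+1}H^{k-c-1})$ vanishes on $V$. So for every rational $E\in T_\alpha V$,
\[
Q(\alpha,\alpha)=Q(\alpha,E)=0,\qquad Q(\alpha,H)>0 .
\]
The plane spanned by $\alpha$ and $H$ is hyperbolic, so $Q$ is negative semidefinite on its orthogonal complement. Write $E=\lambda\alpha+E'$ with $E'$ in this complement. By \eqref{eff} and \eqref{pos},
\[
0\le Q(\alpha+\varepsilon E,\alpha+\varepsilon E)=\varepsilon^2Q(E',E').
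\]
Hence $E'$ lies in the kernel of $Q$, that is,
\begin{equation}\label{prop}
Q(E,\cdot)=\lambda\,Q(\alpha,\cdot).
\end{equation}

\step{Step 4: conclusion.}
Consider the polynomial map from $V$ to the dual of $N^1(X)$ given by
\[
\gamma(\alpha)(D)=\Phi(D\,\alpha^cH^{k-c-1}).
\]
At the points of Step 3, its derivative in the direction $E$ is $c\,Q(E,\cdot)$. By \eqref{prop} this is proportional to $\gamma(\alpha)\neq0$. So the projectivization of $\gamma$ has zero differential on a Zariski dense set, and it is constant. Call its value $[\gamma_0]$.

We have $\gamma(\alpha)(\alpha)=0$ on $V$. So $\gamma_0$ vanishes on $V$, and hence on $H$. But $\gamma(\alpha)(H)>0$ at the points of Step 3, a contradiction.
\end{proof}

\section{Boundedness results for primitive pairs}\label{s4}

In this section $(X,\Delta)$ is a primitive pair of dimension $n$. The results needed later are Propositions \ref{rc} and \ref{degree}.

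\subsection{Vanishing orders at the generic point}

Let $D$ be a big Weil divisor and $K=\C(X)$. On $X_{\rm reg}$, filter $H^0(X,kD)\otimes\cO$ by the kernels of the jet evaluation maps. The graded pieces are subsheaves
\[
\mathcal G_{k,j}\subset\Sym^j\Omega^1\otimes\cO(kD),\qquad \sum_j\operatorname{rk}\mathcal G_{k,j}=h^0(kD),\qquad\sum_jc_1(\mathcal G_{k,j})=0 .
\]
We view the generic fiber $G_{k,j}$ of $\mathcal G_{k,j}$ as a space of forms of degree $j$ on $T=\operatorname{Der}_\C(K)$. It consists of the leading terms along the diagonal of the expressions $\sum u_i(x)s_i(y)$ that vanish to order $j$ there, where $u_i\in K$ and $s_i\in H^0(kD)$. Multiplying such expressions, and differentiating them in $x$, gives
\[
G_{k,j}\cdot G_{k',j'}\subset G_{k+k',j+j'},\qquad\partial_vG_{k,j}\subset G_{k,j-1}\quad(v\in T).
\]
This differentiation argument goes back at least to \cite{EKL95}. The following is a directional version of the successive minima of \cite{AI20}:
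\[
w_D(v)=\sup\{j/k:\ P(v)\ne0\text{ for some }P\in G_{k,j}\}.
\]
Let $T_D(t)$ be the span of the vectors $v$ with $w_D(v)\le t$.

\begin{Lem}\label{width}
(1) We have $w_D\le nt$ on $T_D(t)$. If $T_D(t)=T$, then $\vol(D)\le(nt)^n$.

(2) If $D'$ is big and $D-D'$ is pseudo-effective, then $w_{D'}\le w_D$.
\end{Lem}

\begin{proof}
(1) Let $P\in G_{k,j}$ with $P(v+v')\neq0$. Then $\partial_v^a\partial_{v'}^bP\ne0$ for some $a+b=j$. So $\partial_{v'}^bP\in G_{k,a}$ is nonzero at $v$, and $\partial_v^aP\in G_{k,b}$ is nonzero at $v'$. Thus $w_D$ is subadditive. It is also invariant under scaling, which gives the first claim. If $T_D(t)=T$, then $G_{k,j}=0$ for $j>ntk$, which gives the second.

(2) For rational $\delta>0$ the divisor $(1+\delta)D-D'$ is big. Multiplying by a section of a multiple of it gives $w_{D'}\le(1+\delta)w_D$.
\end{proof}

Call a big Weil divisor $D$ \emph{minimal} if $D-N$ is not big for any pseudo-effective Weil divisor $N\not\equiv0$. Degrees of Weil divisors are discrete, so every big Weil divisor is the sum of a minimal one and a pseudo-effective one.

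\begin{Prop}\label{gap}
For each $t_0\ge1$ there is a number $v_0$ with the following property. Let $D$ be minimal, and assume that $T_D(t_0)\ne0$ or $K_X\not\equiv0$. Then $\vol(D)\le v_0$.
\end{Prop}

\begin{proof}
Put $t_{i+1}=2^{n+2}n(n+3)t_i$ and $v_0=(nt_n)^n$. Suppose that $\vol(D)>v_0$. Then $T_D(t_n)\neq T$. So there are consecutive terms $t=t_i$, $t'=t_{i+1}$ with $T_D(t)=T_D(t')\ne T$. Let $\cN\subset\Omega=\Omega_X^{[1]}$ be the saturated subsheaf annihilating $T_D(t)$, and let $N=-c_1(\cN)$.

The divisor $N$ is pseudo-effective by Lemma \ref{prim}(4). Our assumptions and primitivity give $N\not\equiv0$. We will show that $D-2N$ is pseudo-effective. Then $D-N$ is big, contradicting minimality.

Fix a nonzero curve class $\gamma$ that is nonnegative on effective divisors, and put $e=N\cdot\gamma$. We use slopes with respect to $\gamma$, and the tensor product theorem of \cite{GKP16}. Let $\cN/\mathcal E$ be the last Harder--Narasimhan quotient of $\cN$. By Lemma \ref{prim}(4),
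\[
\mu_{\max}(\mathcal E)\le0,\qquad\mu_{\max}(\cN/\mathcal E)\le-e/n,\qquad\mu_{\max}(\Omega/\cN)\le e .
\]
Choose linear coordinates $(\mathbf x,\mathbf y,\mathbf z)$ on $T$ such that $\mathbf x$ spans $\mathcal E$ and $(\mathbf x,\mathbf y)$ spans $\cN$ at the generic point. Order the monomials of tridegree $(a,b,c)$, with $a+b+c=j$, lexicographically by $(b+c,c)$. In codimension one this defines a filtration of $\Sym^j\Omega$ with graded pieces
\[
\Sym^a\mathcal E\otimes\Sym^b(\cN/\mathcal E)\otimes\Sym^c(\Omega/\cN).
\]
It induces a filtration of $\mathcal G_{k,j}$. Let $\bar b$ and $\bar c$ be the averages of $b$ and $c$ over all graded pieces of all the $\mathcal G_{k,j}$, for fixed $k$, weighted by rank. Summing degrees gives
\begin{equation}\label{slope}
0\le kD\cdot\gamma-e\,(\bar b/n-\bar c).
\end{equation}

Suppose that $P\in G_{k,j}$ contains a monomial of degree $c$ in $\mathbf z$. Differentiating in $\mathbf x$ and $\mathbf y$, we get an element of $G_{k,c}$ which is nonzero on $T_D(t)=\{\mathbf x=\mathbf y=0\}$. Hence $\bar c\le ntk$.

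Next take $v$ with $\mathbf x(v)=0$ and $\mathbf y(v)\ne0$. Then $w_D(v)>t'$. So some $P_0\in G_{k_0,j_0}$ with $j_0>t'k_0$ contains a monomial in $\mathbf y,\mathbf z$ alone. Let $k=2lk_0$ with $l\gg0$. The graded space $P_0^l\cdot\bigoplus_jG_{k/2,j}$ has dimension $h^0(kD/2)\ge2^{-n-1}h^0(kD)$. The leading monomials of its nonzero homogeneous elements all satisfy $b+c\ge t'k/2$. Hence
\[
\bar b+\bar c\ge2^{-n-2}t'k=n(n+3)tk .
\]
It follows that $\bar b/n-\bar c\ge2tk\ge2k$. Now \eqref{slope} gives $(D-2N)\cdot\gamma\ge0$, as required.
\end{proof}

\subsection{Consequences for fibrations}

\begin{Lem}\label{minfin}
The classes of minimal divisors of bounded volume lie in finitely many $\PsAut(X,\Delta)$-orbits.
\end{Lem}

\begin{proof}
Let $\phi\colon X\dashrightarrow X'$ be the ample model of such a divisor $D$, and let $D'=\phi_*D$. By Theorem \ref{pol}, there are finitely many triples $(X',\Delta',[D'])$. The divisors contracted by $\phi$ form a subset of the finite set of exceptional divisors over $(X',\Delta')$ of nonpositive discrepancy. So there are finitely many pairs $(\phi,[D'])$ up to $\PsAut(X,\Delta)$. Finally, $D-\phi^*D'$ is effective and $\phi$-exceptional, and its coefficients are less than $1$ by minimality. This leaves finitely many lattice points.
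\end{proof}

The next statement follows from \cite{Xu26} if good minimal models exist. We need it without that hypothesis.

\begin{Prop}\label{rc}
If $K_X\not\equiv0$, then the set of all rational fibrations is birationally finite.
\end{Prop}

\begin{proof}
A big Weil divisor that is not minimal is the midpoint of two distinct big Weil classes $D\pm N$. So the extreme points of the convex hull of the big Weil classes are minimal. They form finitely many orbits by Proposition \ref{gap} and Lemma \ref{minfin}. Apply Theorem \ref{loo}(1) to the big cone, and then Lemma \ref{faces}.
\end{proof}

\begin{Prop}\label{degree}
Fix $v$. The rational fibrations for which some Weil divisor $D$ satisfies $0<\vol(D|_F)\le v$ form a birationally finite set.
\end{Prop}

\begin{proof}
Adding a multiple of $\alpha_f$, we may assume that $D$ is big. Let $(F',D')$ be the ample model of $D|_F$. By Theorem \ref{pol}(1), $lD'$ is very ample for a fixed $l$. Put $t_0=\max(1,l^nv)$.

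A general complete intersection curve of members of $|lD'|$ lies in the locus where $F'$ is smooth and isomorphic to $F$. Its class $\gamma$ is therefore integral on Weil divisors of $X$. It is nonnegative on effective divisors, and $D\cdot\gamma\le t_0$. Moreover $\gamma$ determines $K_f$: this field consists of the functions whose polar divisor has degree zero on $\gamma$.

A nonzero section of $kD'$ vanishes to order at most $kt_0$ at a general point of $F'$. So $T_D(t_0)$ contains the vectors tangent to the fibers. Choose a minimal $D_0$ with $D-D_0$ pseudo-effective. By Lemma \ref{width}(2) and Proposition \ref{gap}, $\vol(D_0)$ is bounded. By Lemma \ref{minfin}, we may then assume that $[D_0]$ is fixed. As $D_0$ is big and $D_0\cdot\gamma\le t_0$, there are finitely many possibilities for $\gamma$.
\end{proof}

\section{Lifting of automorphisms}\label{s5}

The goal of this section is Theorem \ref{lift}. Let $g\colon X\to Y$ be a contraction of a Calabi--Yau pair $(X,\Delta)$. Put $K=\C(Y)$, and let $A$ denote log discrepancy with respect to $(X,\Delta)$.

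For a prime divisor $P$ over $Y$ with local equation $t$, the discriminant coefficient $b_P$ is defined by
\[
1-b_P=\inf A(E)/\operatorname{ord}_E(t),
\]
where $E$ runs over the divisors over $X$ that dominate $P$. On a sufficiently high model $Y'$, let $M$ be the moduli divisor. By \cite[Theorems 3.3, 4.1]{Amb05}, there is an effective $M'\sim_\Q M$ such that $(Y',\sum b_PP+M')$ is sub-klt. It pushes forward to a Calabi--Yau pair $(Y,\Delta_Y)$.

Consider the divisors $P$ that are dominated by a prime divisor of $X$ itself. These are the prime divisors of $Y$ and finitely many others, and they satisfy $b_P\ge0$. Extracting the others gives a $\Q$-factorial Calabi--Yau pair $(\hat Y,\Delta_{\hat Y})$ over $Y$. We call $\hat Y$ the \emph{complete base}. Up to SQM, it depends only on the subfield $K$ and on the set of prime divisors of $X$.

\begin{Thm}\label{lift}
One can choose $M'$ such that:

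(1) a finite index subgroup of $\PsAut(\hat Y,\Delta_{\hat Y})$ lifts to $\PsAut(X,\Delta)$;

(2) a finite index subgroup of $\Aut(Y,\Delta_Y)$ lifts to $\Aut(X,\Delta)$.
\end{Thm}

\begin{proof}
Fix a very ample divisor $H$ on $X$, and let $\mathbb F=(X_\eta,\Delta_\eta,\cO(H)_\eta)$ be the polarized generic fiber. Its automorphism group is linear with proper identity component, hence finite. So the abelian variety $\Aut^0(X_\eta,\Delta_\eta)$ maps isogenously onto $\Pic^0(X_\eta)$ by $h\mapsto h^*H-H$.

\step{Step 1: the field of moduli.}
Let $K_M\subset K$ be generated by the ratios of sections of multiples of $M$, and let $k_0$ be its algebraic closure in $\overline K$. By \cite[Theorem 3.3]{Amb05}, after a generically finite base change, the generic fiber of $(X,\Delta)\to Y$ is pulled back from a family over a variety $Y^!$, and $M$ becomes the pullback of a big divisor on $Y^!$. Thus $\C(Y^!)\subset k_0$, and the geometric generic fiber is defined over $k_0$ as a pair. The polarization is algebraically equivalent to one defined over $k_0$. Using the isogeny above, we get $\mathbb F\otimes\overline K\simeq\mathbb F_0\otimes\overline K$ for a triple $\mathbb F_0$ over $k_0$.

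Choose nonconstant generators $u_i=s_i/s_0$ of $K_M$. Taking a convex combination, we choose $M'$ so that its support contains the zeros of $s_0$, $s_i$ and $s_i-s_0$. Let $\varphi\in\PsAut(\hat Y,\Delta_{\hat Y})$ fix each component of $\Delta_{\hat Y}$. Then $\varphi$ multiplies both $u_i$ and $u_i-1$ by constants, so it fixes $u_i$.

Hence there is a finite index subgroup $\Gamma$ that fixes each component of $\Delta_{\hat Y}$ and acts trivially on $K_0=K\cap k_0$. Each $\varphi\in\Gamma$ extends to an automorphism of $\overline K$ over $k_0$.

\step{Step 2: ramification.}
Let $K_1/K_0$ be a finite extension over which $\mathbb F_0$ and all its automorphisms are defined. Let $L/KK_1$ be the splitting field of the torsor $\operatorname{Isom}(\mathbb F_0,\mathbb F)$. Its Galois group embeds in $\Aut(\mathbb F_0)$. Let $P$ be a prime divisor of $\hat Y$ such that $b_P=0$ and $\operatorname{ord}_P$ is trivial on $K_0$. We claim that $L/K$ is unramified over $P$.

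The extension $KK_1/K$ is unramified over $P$. Let $R$ be a discrete valuation ring of $L$ over $P$, with inertia group $I$, and let $E\subset X$ be a prime divisor dominating $P$. Since $b_P=0$, we have $1\ge A(E)\ge\operatorname{ord}_E(t)\ge1$. So over the generic point of $P$, the pair $(X,\Delta+\operatorname{div}t)$ is lc, $E$ is an lc place, and $\operatorname{ord}_E(t)=1$.

Pull this pair back crepantly to the constant family $\mathbb F_0\otimes_{K_1}R$. The resulting boundary is the constant boundary plus $cZ$, where $Z$ is the closed fiber. This pair is lc and has an lc place. Since $\mathbb F_0$ is klt, it follows that $c=1$ and that $Z$ is the only lc place. So $Z$ lies over $E$, with ramification index $\operatorname{ord}_Z(t)=|I|$. Therefore $I$ acts trivially on $Z$. But $I$ acts on $Z$ through its embedding in $\Aut(\mathbb F_0)$. Hence $I=1$, which proves the claim.

\step{Step 3: birational lifts.}
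By Step 2, a branch divisor of $L/K$ on $\hat Y$ is a component of $\Delta_{\hat Y}$, or of $\operatorname{div}u$ for some $u\in K_0$. So it has a finite $\Gamma$-orbit. The conjugates of $L$ under $\Gamma$ thus have fixed degree and are unramified outside a fixed divisor. By purity and finite generation of the fundamental group, there are finitely many of them.

Hence the triples $\varphi^*\mathbb F$, for $\varphi\in\Gamma$, are forms of $\mathbb F$ split by a single finite Galois extension. As $\Aut(\mathbb F)$ is finite, there are finitely many such forms. Shrinking $\Gamma$, we may assume that $\varphi^*\mathbb F\simeq\mathbb F$ for all $\varphi\in\Gamma$. Such an isomorphism is a birational self-map $\psi$ of $X$ lifting $\varphi$. Let $\tilde\Gamma$ be the group of all these lifts.

\step{Step 4: proof of (1).}
Let $\theta$ be a rational $r$-canonical form with divisor $-r\Delta$. Then $\psi^*\theta=u\theta$ with $u\in K$. Comparing discriminants gives $\operatorname{ord}_P(u)=r(b_P-b_{\varphi(P)})=0$ for every prime divisor $P$ of $\hat Y$. So $u$ is constant, and $\psi$ is crepant.

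Thus $\tilde\Gamma$ permutes the divisors with $A\le1$. These are the prime divisors of $X$, together with a finite set $\Sigma$ of exceptional ones. The horizontal members of $\Sigma$ are permuted, as $\psi$ is an isomorphism on generic fibers. So are the vertical members that dominate no divisor of $\hat Y$, by the definition of $\hat Y$. Each remaining member lies over a prime divisor of $\hat Y$ that is dominated by at least two divisors with $A\le1$. Such primes form a finite invariant set. So a finite index subgroup of $\tilde\Gamma$ preserves $\Sigma$, and it consists of pseudo-automorphisms.

\step{Step 5: proof of (2).}
A finite index subgroup of $\Aut(Y,\Delta_Y)$ preserves the divisors extracted on $\hat Y$. By Step 4, a smaller finite index subgroup is the image of a group $\Gamma'\subset\tilde\Gamma\cap\PsAut(X,\Delta)$. Let $\tilde X\to X$ be a small $\Q$-factorialization. For $\psi\in\Gamma'$, the map $\psi\colon\tilde X\dashrightarrow X$ is the ample model over $Y$ of $\psi^*H$, and $\psi^*H\sim H+(\text{a vertical divisor})$. It suffices to show that divisors of this form have finitely many ample models over $Y$. Indeed, the biregular elements then have finite index in $\Gamma'$.

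Vertical $\Q$-divisors modulo pullbacks of $\Q$-Cartier divisors form a finite-dimensional space. Choose effective vertical Cartier divisors $D_1,\dots,D_s$ generating it as a cone, and let $D_0$ be the pullback of a member of $|H|$. As in \cite{BCHM}, consider $W=\mathbb P(\bigoplus\cO_{\tilde X}(D_i))$. The sections defining the $D_i$ give a divisor $\Xi\in|\cO_W(1)|$ that contains no stratum of the coordinate divisors.

Let $\Delta_W$ be the sum of the pullback of $\Delta$, the coordinate divisors, and $\varepsilon\Xi$, for small $\varepsilon>0$. Then $(W,\Delta_W)$ is dlt and its lc centers dominate $Y$. The divisor $K_W+\Delta_W\sim_\Q\varepsilon\Xi$ is semiample over a dense open subset of $Y$. By \cite[Theorem 1.1]{HX13}, such a pair has a good minimal model over $Y$. So the multigraded $\cO_Y$-algebra of sections of $D_0,\dots,D_s$ is finitely generated. Its rays have only finitely many ample models, see \cite{KKL16}.
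\end{proof}

\section{Finiteness of fiber space structures}

We now treat quotients of irreducible Calabi--Yau varieties. The outcome is Theorem \ref{icy}.

\begin{Prop}\label{below}
Let $(Z,\Delta)$ be primitive.

(1) The complete base $\hat Y$ of a nonconstant rational fibration is primitive, and $K_{\hat Y}\not\equiv0$. In particular it is rationally connected.

(2) Let $Z^+\to Y$ run over a birationally finite set of rational fibrations, and let $Y\to B$ run over all contractions. Then the compositions form a birationally finite set.
\end{Prop}

\begin{proof}
(1) We have $q(\hat Y)=0$. Let $0\ne\cN\subset\Omega^{[1]}_{\hat Y}$ have numerically trivial, hence torsion, determinant. Every prime divisor of $Z$ dominates either $\hat Y$ or a divisor on it. So $\cN$ pulls back to a subsheaf of $\Omega_Z^{[1]}$ with torsion determinant and rank less than $\dim Z$. This is impossible. The last assertion is Lemma \ref{prim}(3).

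(2) We may assume that the field $\C(Y)$ is fixed. The complete bases are then SQMs of a single $\hat Y$. Each $Y\to B$ is either birational or gives a rational fibration of $\hat Y$. Apply (1), Proposition \ref{rc} and Theorem \ref{lift}(1).
\end{proof}

For the rest of this section, $X$ is a terminal irreducible Calabi--Yau variety of dimension $n$, and $(Z,\Delta)$ is a quotient of $X$ by a finite group $G$. Given a rational fibration $Z^+\to B$, normalize $Z^+$ in $\C(X)$ and take the Stein factorization. This gives a $G$-equivariant fibration of a small modification of $X$, which we call the \emph{lift}.

\begin{Prop}\label{tame}
The rational fibrations of $Z$ whose lift has abelian or K3 general fibers form a birationally finite set.
\end{Prop}

\begin{proof}
By \cite[Theorem A; Theorems 4.10, 7.4]{EFGMS}, abelian and K3 fibrations of irreducible Calabi--Yau $n$-folds are birational, as fibrations, to members of a family of finite type. Stratify this family and transport a relatively ample divisor. We get Weil divisors with positive bounded volume on the general fibers. Apply Proposition \ref{degree} to a small $\Q$-factorialization of $X$. It follows that the generic fibers $F_\eta$ of the lifts lie in finitely many isomorphism classes of schemes.

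Fix one of them, of dimension $k$. Let $\Lambda$ be its lattice of numerical divisor classes, and let $\mathcal C$ be the component of $\{L^k>0\}$ containing the ample classes. This is a convex cone. The automorphisms of $\Lambda$ preserving $L^k$ and $\mathcal C$ form an arithmetic group, so this group has finitely many conjugacy classes of finite subgroups \cite{Bor62}. The group $G$ acts through such a subgroup. Hence it fixes some $L\in\Lambda\cap\mathcal C$ with $L^k$ bounded.

In the abelian case $L$ is ample. In the K3 case, replace $L$ by the unique nef class in its orbit under the Weyl group of the geometric generic fiber. This class is invariant under $G$ and under the Galois group, so a bounded multiple of it lies in $\Lambda$. In both cases, the pushforward to $Z$ of a divisor of class $L$ has positive bounded volume on the general fiber. Now apply Proposition \ref{degree} to $Z$.
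\end{proof}

\begin{Thm}\label{icy}
The fibrations $Z\to B$ with $\dim B<n/2$, or $\dim B\ge n-2$, or $q(F)>0$, form a birationally finite set.
\end{Thm}

\begin{proof}
If $\dim B\ge n-2$, the general fiber of the lift is an elliptic curve, an abelian surface or a K3 surface. So Proposition \ref{tame} applies.

Suppose that $q(F)>0$. Then $\Aut^0$ of the generic fiber of the lift is a nonzero abelian variety. Its orbits are the fibers of a contraction, by the Nishi--Matsumura theorem, see \cite{Bri10}. This contraction is canonical, so it descends to a contraction of the generic fiber of $Z\to B$. Let $D$ be a general member of a linear system on $Z$, without fixed components, which is free on the generic fiber and defines this contraction there.

By \cite[Theorem 1.1]{HX13}, $(Z,\Delta+\varepsilon D)$ has a good minimal model over $B$. It is an SQM, since $D$ is movable. We obtain contractions $Z^+\to Y\to B$ such that the lift of $Z^+\to Y$ has abelian general fibers. Now apply Propositions \ref{tame} and \ref{below}(2).

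Finally, suppose that $q(F)=0$ and $0<\dim B<n/2$. By Theorem \ref{factor}, these fibrations factor through finitely many contractions with targets of dimension less than $n$. Apply Proposition \ref{below}(2).
\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem \ref{main}]
(1) We may assume that $(X,\Delta)$ is $\Q$-factorial and terminal. Let $\pi\colon\prod X_j\to X$ be the cover of Theorem \ref{decomp}, with group $G$. Choose one index $j$ in each $G$-orbit, and let $Z_j$ be a quotient of $X_j$ by its stabilizer.

Let $f\colon X\to B$ be one of our fibrations. Only the abelian factor can be irregular, so $\pi^*\alpha_f$ is a sum of semiample divisors pulled back from the factors. Thus the Stein factorization of $f\circ\pi$ is a product of contractions. It induces contractions $f_j$ of the $Z_j$, whose base and fiber dimensions are at most those of $f$.

As $f$ varies, the fields of the $f_j$ lie in finitely many orbits under pseudo-automorphisms of the pair $Z_j$:
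\begin{itemize}
\item For $j=0$, this follows from Lemma \ref{prim}(2) and Proposition \ref{rc}.
\item For abelian and symplectic factors, it follows from Lemma \ref{faces} and the movable cone conjecture for their finite quotients \cite{Gac25}.
\item For irreducible Calabi--Yau factors, it is Theorem \ref{icy}. Note that in dimension at most $5$ that theorem covers every fibration.
\end{itemize}

So we can choose SQMs $Z_j^+$, ample Cartier divisors $H_j$, and semiample Cartier divisors $a_j$ defining the fields of the $f_j$, such that the triples $(Z_j^+,H_j,a_j)$ lie in finitely many isomorphism classes. Normalize $Z_j^+$ in $\C(X_j)$, and transport the result to the other factors by $G$. We get a small modification $X^+=(\prod X_j^+)/G$ of $X$.

Pull $\sum H_j$ and $\sum a_j$ back to $\prod X_j^+$ and push them forward to $X^+$. We get an ample Cartier divisor $H$ and a semiample Cartier divisor $a$ defining $K_f$, with $(H+a)^n$ bounded. By Theorem \ref{pol}, the triples $(X^+,\Delta^+,[H+a])$ lie in finitely many isomorphism classes. For each of them there are finitely many possible classes $[a]$, and $[a]$ determines the fibration.

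(2) Let $\tilde X$ be a $\Q$-factorial terminalization of $(X,\Delta)$. By (1), we may transport our fibrations to diagrams $\tilde X_i\to X_i\to B_i$ and assume that the field $\C(B_i)$ is fixed. Here $\tilde X_i$ is an SQM of $\tilde X$, and $(X_i,\Delta_i)\simeq(X,\Delta)$. Each $B_i$ is then a birational contraction of an SQM of a fixed complete base $\hat Y$.

The cone conjecture holds for $(\hat Y,\Delta_{\hat Y})$ and its SQMs, by \cite{Tot10} or \cite[Theorem 1.3]{Xu26}. So the models $B_i$ are finite up to $\PsAut(\hat Y,\Delta_{\hat Y})$. By Theorem \ref{lift}(1), we may assume that they all equal one model $B$.

The $X_i$ now correspond to Mori faces of the effective movable cone of $\tilde X_1$ over $B$. In relative dimension at most $2$, these faces are finite up to relative pseudo-automorphisms of the pair \cite{MS24}. So the morphisms $(X_i,\Delta_i)\to B$ lie in finitely many isomorphism classes, which is the assertion.
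\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (a) is Theorem \ref{icy} for a $\Q$-factorial terminalization of $X$, with $G$ trivial.

For (b), by Theorem \ref{factor} we may assume that the fibrations factor through a single $X\to Y$ with $\dim Y\le2b<n$. By Theorem \ref{lift}(2), it suffices to show that the contractions $Y\to B$ are finite up to $\Aut(Y,\Delta_Y)$.

Let $\tilde Y\to Y$ be a small $\Q$-factorialization. It is rationally connected by Proposition \ref{below}(1). By \cite[Theorem 1.3]{Xu26}, its effective nef cone has a rational polyhedral fundamental domain $\Pi$. Let $H$ and $\alpha$ be the pullbacks of ample classes on $Y$ and $B$. By Theorem \ref{loo}(2), a single translate of $\Pi$ contains $\alpha$ and $H+t\alpha$ for all $t\gg0$. So, up to $\Aut(\tilde Y,\Delta_{\tilde Y})$, the pair of contractions $\tilde Y\to Y$ and $\tilde Y\to B$ is determined by a pair of faces of $\Pi$. An automorphism that preserves the first contraction descends to $(Y,\Delta_Y)$, and the claim follows.
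\end{proof}

\end{document}
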